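\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\DeclareMathOperator{\lk}{lk}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Chessboard complexes and renaming]{Chessboard complexes past the shellable range and wait-free renaming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hersh's work on Coxeter-like complexes ties shellability to what a network of processors can do. For the chessboard complex $M_{n,N}$ her threshold is $N=2n-1$. The same complex governs wait-free renaming, in which $n$ asynchronous processes must choose distinct names from a list of $N$. It was known that $2n-1$ names are needed when $n$ is a prime power and that $2n-2$ suffice otherwise.

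We prove that at least $2n-\log_2(n+1)$ names are always needed. We also prove that $2n-3$ names suffice if and only if none of $n,n-1,n-2,n-3$ is a prime power and $n$ is not a sum of two distinct powers of one prime. Thus $2n-2$ fails to be optimal for almost all $n$, beginning with $n=57$.
\end{abstract}

\maketitle

\section{Introduction.}

Babson and Reiner [BR] attached a simplicial complex to each tree whose vertices are given capacities. Hersh [He] proved that this Coxeter-like complex is shellable once each vertex has capacity at least its degree minus one. She also showed that a greedy sorting algorithm on the tree forces shellability, so that homology in low degree obstructs an algorithm, and she hoped that this viewpoint would have more to say about networks of processors.

Her basic example is a star with $n$ leaves of capacity one and a center of capacity $N-n$. Its complex is the \emph{chessboard complex} $M_{n,N}$ of nonattacking rook placements on an $n$ by $N$ board. Her condition becomes $N\ge 2n-1$, the range in which Ziegler [Zi] had proved shellability. We ask what processors can still do when this condition fails.

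The task we study is \emph{renaming}, introduced in [ABDPR]. Each of $n$ asynchronous processes starts with an identifier, which may only be compared with other identifiers. The processes communicate through shared read/write memory, and any of them may crash. Each surviving process must output a name in $[N]=\{1,\dots,N\}$, and no two names may coincide. The legal outputs are therefore the faces of $M_{n,N}$. Let $R(n)$ be the least $N$ for which this is possible; Definition~\ref{protocol} recalls the standard topological form of the problem.

The bound $R(n)\le 2n-1$ goes back to [ABDPR], and equality was long believed to hold for all $n$ (see [HS]). Casta\~neda and Rajsbaum [CR1], [CR2] then showed, for $n\geq2$, that $R(n)=2n-1$ if $n$ is a prime power and $R(n)\le 2n-2$ otherwise. Attiya, Casta\~neda, Herlihy and Paz [ACHP] proved $R(n)\geq 2n-2$ when $n-1$ is a prime power. Their reduction gives $R(n)\ge n+q-1$ for each prime power $q\le n$, and hence $R(n)\ge 2n-O(n^{0.525})$ by the bound on prime gaps in [BHP]. To our knowledge these were the best bounds available, and it was open whether fewer than $2n-2$ names ever suffice. The first value they leave undecided is $R(15)$.

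Write $s_p(n)$ for the sum of the digits of $n$ in base $p$. Our main results are the following.

\begin{theorem}\label{log}
For every $n$, we have $R(n)\ge 2n-s_2(n)\ge 2n-\log_2(n+1)$.
\end{theorem}

\begin{theorem}\label{main}
Let $n\ge2$. Then $R(n)\le 2n-3$ if and only if none of $n,n-1,n-2,n-3$ is a prime power and $n$ is not a sum of two distinct powers of the same prime.
\end{theorem}

The integers satisfying these conditions have density one, and begin $57,58,77,78,87,88$. The proofs have four parts:
\begin{enumerate}
\item a reduction of renaming with $2n-3$ names to finding a continuous map which meets the vertices of $M_{n,2n-3}$ only at isolated points;
\item a system of linear equations over $\mathbb Z$, whose solutions we call \emph{linear protocols}, from which such a map can be built;
\item three obstructions, coming from a Borsuk--Ulam argument, a congruence and a curvature argument;
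\item a solution of the linear system, one prime at a time, whenever these obstructions are absent.
\end{enumerate}
Signed counts of simplices, and the role of the greatest common divisor of binomial coefficients, come from [CR1], [CR2]. Working one prime at a time is also \"Ozaydin's method [Oz]. Other borrowed ideas are credited where they are used.

We do not determine $R(n)$ for every $n$, and Section~\ref{last} says what remains. We also do not address Hersh's other problem, that of finding the exact connectivity of each Coxeter-like complex.

\section{Protocols, chains and an extension lemma}

A \emph{prime power} is a number $p^a$ with $a\ge1$, whereas a \emph{power of $p$} may be $1$. For a finite set $S$ of positive integers, called \emph{positions}, let $\Delta^S$ be the simplex on $S$ and let $X_S$ be the chessboard complex on $S\times[N]$. Put $X_k=X_{[k]}$. We identify sets of positions of equal size by the order-preserving bijection. An object attached to the faces of $\Delta^{[n]}$ is \emph{rank-symmetric} if it is respected by these identifications. A simplicial map is \emph{nondegenerate} if it is injective on each simplex.

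\begin{definition}\label{protocol}
A \emph{protocol} for $n$ processes and $N$ names is a rank-symmetric subdivision of $\Delta^{[n]}$, together with a rank-symmetric nondegenerate simplicial map to $X_n$ sending each $\Delta^S$ into $X_S$.
\end{definition}

By the topological characterization of wait-free computability, renaming is solvable exactly when a protocol exists; see [HS], [CR2], [HKR]. We take this as the definition of $R(n)$.

Call a $d$-dimensional complex \emph{Cohen--Macaulay} if the link of each face with $i\ge0$ vertices is $(d-1-i)$-connected. By [BLVZ], for $k\le N$ the complex $M_{k,N}$ is $(\nu-2)$-connected, where $\nu=\min\{k,\lfloor (k+N+1)/3\rfloor\}$. Its links are the complexes $M_{k-i,N-i}$. Thus $M_{k,N}$ is Cohen--Macaulay if $N\ge 2k-1$, and it is $(k-3)$-connected if $N\ge \max\{k,2k-4\}$.

A \emph{word} on $S$ is an injection $S\to[N]$, that is, a facet of $X_S$. Let $C(S)$ be the free abelian group on these words, whose elements we call \emph{chains}. Restriction of words gives a map $c\mapsto c|_T$ for $T\subseteq S$. The integer $\deg c=c|_\emptyset$ is the sum of the coefficients. A chain $c$ is
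\begin{itemize}
\item \emph{closed at $j$} if $c|_{S\setminus j}=0$, and a \emph{cycle} if it is closed at every $j\in S$;
\item \emph{spreadable} if $c|_T$ depends only on $|T|$.
\end{itemize}
If $g:\Delta^S\to X_S$ is continuous and sends each $\Delta^T$ into $X_T$, then the degrees of $g$ over the facets of $X_S$ form a chain, \emph{the chain of $g$}. Its restriction to $T$ is the chain of $g|_{\Delta^T}$. In particular, the chain of a protocol is spreadable of degree one.

The vanishing of homology below the top degree may be restated as follows.

\begin{lemma}\label{fill}
If $N\ge 2k-1$, then any chains $c^j\in C([k]\setminus j)$, $j\in[k]$, which agree on overlaps are the restrictions of a single chain in $C([k])$.
\end{lemma}

Hence there is a spreadable chain of degree one on $m$ positions using $2m-1$ names. For chains $a$ and $b$ on $m_1$ and $m_2$ positions, using disjoint sets of names, the \emph{shuffle} is
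\[
a\diamond b=\sum_{T\subseteq[m],\ |T|=m_1} a_T\otimes b_{[m]\setminus T},\qquad m=m_1+m_2,
\]
where subscripts indicate the positions occupied. If $a$ and $b$ are spreadable, then so is $a\diamond b$, because
\begin{equation}\label{shuffle}
(a\diamond b)|_U=\sum_{T\subseteq U}\binom{m-|U|}{m_1-|T|}\,a|_{T}\otimes b|_{U\setminus T}.
\end{equation}
Here each factor is restricted to the indicated number of positions. The degree of $a\diamond b$ is $\binom{m}{m_1}\deg a\deg b$. If $m\geq 2$ is not a prime power, the numbers $\binom m{m_1}$ with $0<m_1<m$ are coprime. For such $m$ there is therefore a spreadable chain of degree one using only $2m-2$ names.

An \emph{octahedron} is a cycle $(y_1-y_1')\otimes\cdots\otimes(y_l-y_l')$ on $2l$ distinct names.

\begin{lemma}\label{octa}
If $N\ge 2l$, then the cycles in $C([l])$ are spanned by octahedra.
\end{lemma}

\begin{proof}
Use induction on $l$. Fix a cycle $\zeta$ and a name $z$. The part of $\zeta$ having $z$ in a given position is a sum of terms $\pm z\otimes o$, with $o$ an octahedron on the other positions. Each $o$ misses some name $y\neq z$. Subtracting the octahedra $\pm(z-y)\otimes o$, we may assume that $\zeta$ avoids $z$. Now write $\zeta=\sum_y y\otimes\zeta_y$. As $\sum_y\zeta_y=0$, we have $\zeta=\sum_y(y-z)\otimes\zeta_y$. Each $\zeta_y$ is a cycle avoiding $y$ and $z$, so induction applies.
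\end{proof}

The next lemma is standard; compare [GRW, Theorem 2.4] and the convergence arguments in [HS].

\begin{lemma}\label{extend}
Let $D$ be a triangulated PL $d$-ball, and let $Y$ be Cohen--Macaulay of dimension at least $d$. Any nondegenerate map $\partial D\to Y$ extends to a nondegenerate map on a subdivision of $D$ which leaves $\partial D$ unchanged.
\end{lemma}

\begin{proof}
Use induction on $d$. Relative simplicial approximation [Ze] gives a simplicial extension $h$. Call a simplex \emph{bad} if each of its vertices has the same image as another of its vertices. Let $\sigma$ be a bad simplex of maximal dimension. It does not lie in $\partial D$, so $\lk\sigma$ is a sphere. By maximality, $h$ maps $\lk\sigma$ nondegenerately to $\lk h(\sigma)$, which is Cohen--Macaulay of dimension at least $d-\dim\sigma$. Extend this map nondegenerately over a subdivision $D'$ of the cone on $\lk\sigma$, and replace $\sigma*\lk\sigma$ by $\partial\sigma*D'$. This removes $\sigma$ and creates no new bad simplex. Repeat until none remain.
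\end{proof}

\section{A linear protocol implies a protocol}\label{realize}

The following definition is modelled on the signed sum of the facets around one vertex of a protocol, where $S$ is the smallest face containing that vertex.

\begin{definition}\label{germ}
A \emph{germ} for $m$ processes, of \emph{order} $k$, \emph{rank} $i$ and \emph{name} $z$, assigns a chain $\Phi_S\in C([m])$ to each $k$-subset $S\subseteq[m]$. Writing $s$ for the $i$-th element of $S$, we require that
\begin{enumerate}
\item every word in $\Phi_S$ has the name $z$ at $s$;
\item $\Phi_S$ is closed at every $j\in S\setminus s$;
\item for $T\supseteq S$, the chain $\Phi_S|_T$ depends only on the order type of the pair $(T,S)$.
\end{enumerate}
Its \emph{core} is $\Phi_S|_S$. Germs of order one are called \emph{solo}.
\end{definition}

For $s\in[m]$, let $\widehat\Phi_s$ be the sum of the $\Phi_S$ over all $S$ whose $i$-th element is $s$. If $s\in T$, then only the sets $S\subseteq T$ contribute to $\widehat\Phi_s|_T$, by (2). Hence $\widehat\Phi$ is a solo germ.

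\begin{definition}
A \emph{linear protocol} is a chain $c\in C([m])$, together with a germ $\Phi^{k,i,z}$ of each order $k$, rank $i$ and name $z$, such that
\begin{equation}\label{linear}
c=\sum_{k,i,z}\widehat\Phi^{k,i,z}_s\qquad\text{for every }s\in[m].
\end{equation}
Its \emph{degree} is $\deg c$.
\end{definition}

Linear protocols form an abelian group, and their chains are spreadable. If $\Gamma$ is a germ of order at least two, we may add it to the germ of the same type and subtract $\widehat\Gamma$ from the solo germ of the same name. We call this an \emph{exchange}. It leaves $c$ unchanged.

For the rest of this section $n\ge6$ and $N=2n-3$. The aim is to prove the following.

\begin{theorem}\label{implies}
Suppose that neither $n-2$ nor $n-3$ is a prime power. Suppose also that there is a linear protocol of degree one for $n$ processes and $2n-3$ names, in which only one solo germ is nonzero. Then $R(n)\le 2n-3$.
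\end{theorem}

\subsection{Conical maps}
Let $u$ lie in the relative interior of $\Delta^S$. Choose a small simplex $\sigma_u$ which is a neighborhood of $u$ in that relative interior, and a small $\epsilon>0$. For $T\supseteq S$, let $L_u^T$ be the join of $\partial\sigma_u$ with the simplex spanned by the points $(1-\epsilon)u+\epsilon t$ for $t\in T\setminus S$. It has dimension $|T|-2$, and is a sphere if $T=S$ and a ball otherwise. The cone $u*L_u^T$ is a neighborhood of $u$ in $\Delta^T$.

Consider a rank-symmetric continuous map $g:\Delta^{[n]}\to X_n$ sending each $\Delta^S$ into $X_S$. Call it \emph{conical} if only finitely many points, the \emph{special points}, are sent to vertices, and these have disjoint, rank-symmetrically chosen neighborhoods as above on which
\[
g((1-t)u+t\xi)=(1-\tfrac t2)\,g(u)+\tfrac t2\,\lambda_u(\xi)
\]
for some map $\lambda_u:L_u^{[n]}\to\lk g(u)$.

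\begin{proposition}\label{conical}
If a conical map exists, then so does a protocol.
\end{proposition}

\begin{proof}
Let $W$ be the complement of the open neighborhoods of the special points. Triangulate $W$ rank-symmetrically, so that its intersections with the faces $\Delta^S$ and the sets $L_u^T$ are subcomplexes. For a simplex $\sigma$, let $\tau(\sigma)$ be the set of vertices of $X_n$ whose barycentric coordinate is positive throughout $g(\sigma)$. The open stars of the edges of $X_n$ cover $g(W)$, so after barycentric subdivisions we have $|\tau(\sigma)|\ge2$ for all $\sigma$.

Let $\Delta^S$ be the smallest face containing $\sigma$, and put
\[
Y(\sigma)=\tau(\sigma)*\lk_{X_S}\tau(\sigma).
\]
If $\sigma\subseteq L_u^{[n]}$, then $g(u)\in\tau(\sigma)$, and in this case we delete the vertex $g(u)$ from $Y(\sigma)$.

Since $N=2n-3$, the link in $X_S$ of a face with at least two vertices is Cohen--Macaulay. So $Y(\sigma)$ is Cohen--Macaulay of dimension at least $\dim\sigma$. Also $Y(\sigma')\subseteq Y(\sigma)$ whenever $\sigma'\subseteq\sigma$. By induction on dimension, Lemma~\ref{extend} subdivides each $\sigma$ and maps it nondegenerately into $Y(\sigma)$. We make the same choices for simplices that are identified by rank symmetry. Each $L_u^{[n]}$ is mapped into $\lk g(u)$, so we finish by coning it from $u$ and sending $u$ to $g(u)$.
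\end{proof}

Let $u$ be a special point over the vertex $v$. Its \emph{local chain} in $\Delta^T$ is the element of $C(T)$ recording the degree of the cone at $u$ over points near $v$, in each facet containing $v$. Apart from the letter $v$ and an orientation sign, this is the chain of $\lambda_u$ on $L_u^T$. Degrees over a facet can be computed arbitrarily close to one of its vertices. Therefore
\begin{equation}\label{local}
\text{\parbox{0.8\textwidth}{the part of the chain of $g|_{\Delta^T}$ containing $v$ is the sum of the local chains of the special points over $v$.}}
\end{equation}

\subsection{Proof of Theorem~\ref{implies}}
We begin with two normalizations.

First, for $k=2,3$, any chain on $k$ positions which has the name $z$ at $i$ and is closed elsewhere is the core of a germ. By Lemma~\ref{octa} we may take the chain to be $z\otimes o$ with $o$ an octahedron. This leaves $2(n-k)-2$ names. As $n-k$ is not a prime power, they support a spreadable chain $\gamma$ of degree one on $n-k$ positions. Put $\Phi_S=(z\otimes o)_S\otimes\gamma_{[n]\setminus S}$.

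Second, let $\Phi$ be the nonzero solo germ, and let $x$ be its name. It has degree one. Exchanges with germs of order two let us assume that $\Phi_{\{s\}}|_{\{s,t\}}$ is a single word, both for $s<t$ and for $s>t$.

Put $c_k=c|_{[k]}$. We construct $g$ on $\Delta^{[k]}$ for $k=1,\dots,n$, and copy it to all faces of the same size. For $k<n$, each special point $u$ interior to $\Delta^{[k]}$, with image $(i,z)$, will receive a germ $\Phi^u$ of order $k$, rank $i$ and name $z$. We require the following.
\begin{itemize}
\item[(a)] The germs of the interior special points over $(i,z)$ add up to $\Phi^{k,i,z}$.
\item[(b)] For $S\subseteq T\ne[n]$, the copy of $u$ in $\Delta^S$ has local chain $\Phi^u_S|_T$ in $\Delta^T$.
\end{itemize}
By \eqref{linear} and \eqref{local}, these imply that $g|_{\Delta^{[k]}}$ has chain $c_k$.

\smallskip
\emph{Extending the link maps.} Suppose that $\lambda_u$ is given on the sphere $L_u^S$, with local chain the core of $\Phi^u$. We extend it over the balls $L_u^T$ by induction on $|T|$, making one choice for each order type of $(T,S)$. By (2) and (3) of Definition~\ref{germ}, the map already defined on $\partial L_u^T$ has as its chain the boundary of the required one.

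For $T\ne[n]$, the target $\lk_{X_T}g(u)$ is $(|T|-3)$-connected. If $|T|\ge3$, an extension therefore exists, and the Hurewicz theorem lets us correct its chain by any cycle. If $|T|=2$, then $L_u^T$ is a point, and we use the second normalization. For $T=[n]$, the target $M_{n-1,2n-4}$ is $(n-4)$-connected and the boundary map is null-homologous, so again it extends. In each case we choose the neighborhood of $u$ small enough to miss those chosen earlier.

\smallskip
Let $X_k^\circ$ be $X_k$ with its vertices removed. Up to homotopy, $X_k$ arises from $X_k^\circ$ by attaching cones on the vertex links. At stage $k\geq2$, remove from $\Delta^{[k]}$ the neighborhoods of the special points on its boundary. What remains is a ball $W_k$, and $g$ already maps $\partial W_k$ to $X_k^\circ$.

\smallskip
\emph{Stage $k=1$.} Send the point to $(1,x)$ and give it the germ $\Phi$.

\smallskip
\emph{Stages $k=2,3$.} Extend $g$ over $W_k$ so that the total chain is $c_k$. The vertex links of $X_k$ are finite sets or connected graphs. So we may deform this extension, keeping its boundary fixed, until it meets the vertices only at finitely many conical points. By adding detours, we may assume there is at least one such point over each vertex.

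By \eqref{linear} and \eqref{local}, the local chains of the new points over $(i,z)$ add up to the core of $\Phi^{k,i,z}$. Give all but one of these points any germ with the correct core, using the first normalization. Give the last one the germ forced by (a), which then also has the correct core.

\smallskip
\emph{Stages $4\le k\le n-1$.} Place one special point in $W_k$ over each vertex $(i,z)$, and give it the germ $\Phi^{k,i,z}$. By the Hurewicz theorem, its core is represented by a map from $S^{k-2}$ to the link. Let $W_k'$ be $W_k$ with the neighborhoods of these points removed.

Since $X_k$ is $(k-2)$-connected, we can extend $g$ over $W_k'$ as a map to $X_k$, with total chain $c_k$. The class of this extension in
\[
H_{k-1}(X_k,X_k^\circ)=\bigoplus_v \widetilde H_{k-2}(\lk v)
\]
records its degrees near the vertices. These are the coefficients of $c_k$ minus those of the local chains, and they vanish by \eqref{linear}. Thus $g(\partial W_k')$ is null-homologous in $X_k^\circ$.

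The vertex links are $(k-3)$-connected, and in particular simply connected. By van Kampen's theorem and the homology sequence, $X_k^\circ$ is also $(k-3)$-connected. The only obstruction to extending $g|_{\partial W_k'}$ to a map $W_k'\to X_k^\circ$ is therefore the homology class of the boundary, which is zero. Use such an extension.

\smallskip
\emph{Stage $k=n$.} The complex $X_n$ is $(n-3)$-connected, and the chain of $g|_{\partial\Delta^{[n]}}$ is the boundary of $c$. So $g$ extends over $W_n$, giving an element of $\pi_{n-1}(X_n,X_n^\circ)$. The vertex links and $X_n^\circ$ are $(n-4)$-connected, and the pair $(X_n,X_n^\circ)$ is $(n-3)$-connected. As $n\ge6$, homotopy excision and the suspension theorem [Ha, Section 4.2] show that
\[
\bigoplus_v\pi_{n-2}(\lk v)\longrightarrow \pi_{n-1}\Big(\bigvee_v\Sigma\lk v\Big)\cong\pi_{n-1}(X_n,X_n^\circ)
\]
is onto. Hence the extension can be deformed, keeping its boundary fixed, to a conical one. Proposition~\ref{conical} completes the proof. \qed

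\section{Obstructions to renaming}\label{obstruct}

Let $c$ be the chain of a protocol and let $p$ be a prime. Cut $[n]$ into $r$ consecutive blocks whose sizes are powers of $p$. For $A_1,\dots,A_r\subseteq[N]$, let $\Lambda([A_1],\dots,[A_r])\in\mathbb F_p$ be the sum of the coefficients of those words of $c$ in which, for each $i$, block $i$ has all its names in $A_i$. Extend $\Lambda$ multilinearly to formal combinations of the symbols $[A]$. Write $\bar A$ for the complement of $A$, and $\one$ for the symbol of the set of all names. Then:
\begin{itemize}
\item[(i)] $\Lambda(\one,\dots,\one)=1$;
\item[(ii)] in any argument, $[\bar A]$ may be replaced by $\one-[A]$;
\item[(iii)] $\Lambda([A_1],\dots,[A_r])=0$ if $|A_1\cup\dots\cup A_r|<n$.
\end{itemize}
To see (ii), apply inclusion--exclusion within a block of size $q$. By spreadability, the $\binom qj$ terms that constrain $j$ positions are equal, and $p$ divides $\binom qj$ for $0<j<q$. Property (iii) is the pigeonhole principle.

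Taking $r=1$, $N=2n-2$ and $|A|=n-1$ recovers the result of [CR1] that $R(n)\ge 2n-1$ for prime powers. For $p=2$ we can treat any number of blocks, by imitating the cochain proof of the Borsuk--Ulam theorem.

\begin{proof}[Proof of Theorem~\ref{log}]
Use $p=2$ and the $r=s_2(n)$ blocks given by the binary expansion of $n$. The case $n=1$ is trivial, so assume $n>r$. Suppose there is a protocol with $N=2n-r-1$.

The sets $A$ with $n-r\le|A|\le n-1$ form a poset which is preserved by complementation. It is a rank selection of a Boolean lattice with $r$ ranks, so its order complex is $(r-2)$-connected [Bj]. Work in its ordered chain complex over $\mathbb F_2$, spanned by tuples of pairwise comparable sets, and let a bar denote entrywise complementation. By connectivity there are $j$-chains $h_j$ for $0\le j\le r-1$, with $h_0$ a single vertex and $\partial h_j=h_{j-1}+\bar h_{j-1}$. Define cochains by
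\begin{align*}
\omega_j(A_0,\dots,A_j)&=\Lambda([A_0]+[A_1],\dots,[A_{j-1}]+[A_j],\one,\one,\dots,\one),\\
\eta_j(A_0,\dots,A_j)&=\Lambda([A_0]+[A_1],\dots,[A_{j-1}]+[A_j],[A_j],\one,\dots,\one).
\end{align*}
By (ii) we have $\eta_j(h+\bar h)=\omega_j(h)$. By the Leibniz rule for cup products we have $\eta_{j-1}(\partial h)=\omega_j(h)$. Hence
\[
\omega_j(h_j)=\eta_{j-1}(h_{j-1}+\bar h_{j-1})=\omega_{j-1}(h_{j-1}).
\]
By (i) it follows that $\omega_{r-1}(h_{r-1})=\omega_0(h_0)=1$. But $\eta_{r-1}=0$ by (iii), and so $\omega_{r-1}=0$. This is a contradiction.
\end{proof}

\begin{proposition}\label{two}
If $n=a+b$, where $a>b$ are powers of a prime $p$, then $R(n)\ge 2n-2$.
\end{proposition}

\begin{proof}
By Theorem~\ref{log} we may assume that $p$ is odd. Suppose $N=2n-3$, use blocks of sizes $a$ and $b$, and put $\beta(A)=\Lambda(\one,[A])$. Let $A\subset B$ have sizes $n-2$ and $n-1$. By (iii),
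\[
\Lambda([A],[B]-[A])=0=\Lambda([\bar A],[\bar B]-[\bar A]).
\]
By (ii) this gives $\beta(A)=\beta(B)$. So $\beta$ is constant on the sets of these two sizes. Since $\beta(A)+\beta(\bar A)=1$, the constant is $1/2$.

We finish with the argument of a lemma of Heged\H us [Heg]. Choose disjoint sets of names $D$ and $E$ with $|D|=b-1$ and $|E|=2a-1$. Sum $\beta(D\cup F)$ over all $a$-subsets $F$ of $E$. The sum is $\frac12\binom{2a-1}{a}=\frac12$ in $\mathbb F_p$. On the other hand, a word of length $b$ with names in $D\cup E$ has $j$ names in $E$, where $1\le j\le b<a$. It is counted $\binom{2a-1-j}{a-1}$ times, and this is divisible by $p$. So the sum is also zero, a contradiction.
\end{proof}

The last obstruction is not visible to these counts, since it concerns individual vertices of the subdivision. It is in the spirit of Fisk's work on odd vertices in colorings [Fi].

\begin{proposition}\label{rigid}
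If $n-2$ or $n-3$ is a prime power, then $R(n)\ge 2n-2$.
\end{proposition}

\begin{proof}
Write $n=k+q$, where $k\in\{2,3\}$ and $q=p^a>1$. Suppose there is a protocol with $N=2n-3$. Let $O$ be the boundary of the cross-polytope with vertex set $[2k]$, in which $i$ is opposite $i+k$.

For $Q\subseteq\{2k+1,\dots,2k+q\}$, rank symmetry lets us subdivide and name every face of $O*\Delta^Q$ according to the protocol. Treat $i$ and $i+k$ as the same position $i$, so that each small facet carries a word on $[k]\cup Q$. Give it the sign with which it contributes to the chain of the large facet containing it, multiplied by $-1$ for each vertex of that large facet in $[2k]\setminus[k]$. Adjacent small facets then have opposite signs.

Fix a vertex $u$ of the subdivided $O$, with position $i$ and name $z$. Let $\Phi^Q$ be the signed sum of the words of the facets containing $u$. It is closed at each position in $[k]\setminus i$, it restricts to $\Phi^{Q'}$ for $Q'\subseteq Q$, and it depends only on $|Q|$.

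Split the names other than $z$ into sets $A$ and $A'$ of size $n-2$. For $|Q|=j$, let $\phi_j$ be the sum of the coefficients of the words of $\Phi^Q$ whose names other than $z$ lie in $A$. Then $\phi_q=0$ by the pigeonhole principle. The corresponding sum for $A'$ also vanishes, and by inclusion--exclusion this says that $\sum_j(-1)^j\binom qj\phi_j=0$. Therefore
\begin{equation}\label{tame}
\phi_0\equiv0\pmod p\qquad\text{for every $u$ and every such $A$.}
\end{equation}

If $k=2$, then \eqref{tame} forces the two neighbors of each vertex of the subdivided circle $O$ to have the same name. Two names then alternate around the circle, one for each position. So the vertices $1$ and $2$ receive different names, contrary to rank symmetry.

If $k=3$, then \eqref{tame} and Lemma~\ref{picture} below show that the signed sum of the words of the subdivided sphere $O$ is zero. Let $c$ be the chain of the protocol on three positions, and write $c(w)$ for the coefficient of a word $w$. Adding the contributions of the eight triangles of $O$, we find that the coefficient of $xyz$ in this signed sum is
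\[
c(zxy)+c(yxz)-c(yzx)-c(xzy).
\]
Thus, among the six words on any three names, the sum of $c$ over the two words with a given middle letter does not depend on that letter. So $3$ divides $\deg c=1$, a contradiction.
\end{proof}

It remains to supply the lemma, which is a reduction argument of the kind used for van Kampen diagrams. A \emph{picture} is a connected cubic bipartite plane graph, possibly with multiple edges, with the following extra structure.
\begin{itemize}
\item Its edges are properly colored by $1,2,3$, and its faces are the two-colored cycles.
\item Its vertices carry words on $[3]$, and signs given by the bipartition.
\item The words at the ends of an edge of color $i$ agree outside position $i$.
\end{itemize}
Around a face without color $i$, position $i$ has a constant name $z$. Call this face \emph{tame} if, for every set $A$ of $n-2$ names avoiding $z$, the signed number of its vertices whose other two names lie in $A$ is divisible by $p$. By \eqref{tame}, the dual graph of the subdivided sphere $O$ is a picture with all faces tame.

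\begin{lemma}\label{picture}
If all faces of a picture except at most one are tame, then the signed sum of its words is zero.
\end{lemma}

\begin{proof}
Use induction on the number of vertices. Suppose first that no edge has equal words at its ends. Then there are no faces of length two. A face of length four carries an octahedron $\pm(y_1-y_1')\otimes(y_2-y_2')$. It is not tame, as one sees by taking $A$ to contain $y_1,y_2$ but not $y_1',y_2'$. Euler's formula gives at least six such faces, a contradiction.

So some edge $e$ has equal words at its ends. Delete these two ends and join the loose edges according to color. This preserves the signed sum. If the ends were joined by three edges, nothing is left and we are done. Otherwise, each of the two faces along $e$ either disappears or loses two cancelling vertices.

Now consider the faces that avoid the color of $e$ and pass through its ends. If these are distinct, they merge, and induction applies. If they are the same face and $e$ has a parallel edge, that face just loses two cancelling vertices, and induction applies again.

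In the remaining case, the Jordan curve theorem shows that the graph falls into two pictures $P_1$ and $P_2$. The face splits into faces $F_1$ and $F_2$, whose signed counts add up to the old ones. Number the pictures so that all faces of $P_1$ other than $F_1$ are tame. By induction the signed sum of $P_1$ is zero. Adding the signed counts over all faces of $P_1$ with the same constant position and name as $F_1$ then shows that $F_1$ is tame. Hence $P_2$ has at most one face that is not tame, and induction applies to it as well.
\end{proof}

The prime power case and Propositions~\ref{two} and~\ref{rigid} prove that the conditions in Theorem~\ref{main} are necessary.

\section{A linear protocol with $2n-3$ names}\label{construct}

Let $\Phi$ be a germ, and let $b$ be a spreadable chain on other names. Define $(\Phi\diamond b)_S$ by summing, over all ways to place $\Phi$ on a set of positions containing $S$, the product of $\Phi_S$ with $b$ on the remaining positions. The calculation in \eqref{shuffle} shows that this is a germ.

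Consequently, if $a$ and $b$ are the chains of linear protocols on disjoint sets of names, with germs $\Phi$ and $\Psi$, then $a\diamond b$ is the chain of a linear protocol with germs $\Phi\diamond b$ and $\Psi\diamond a$. For a name $y$ and a spreadable chain $\psi$ avoiding $y$, let $\langle y,\psi\rangle$ denote the solo germ which, for each $s$, places $y$ at $s$ and $\psi$ on the other positions.

\begin{lemma}\label{block}
Let $U$ be a set of names, let $y\in U$, and let $\psi\in C([m-1])$ be spreadable with names in $U\setminus y$.
\begin{enumerate}
\item If $|U|=2m-1$, there is a linear protocol for $m$ processes with names in $U$ whose solo germs all vanish except for $\langle y,\psi\rangle$. Its degree is $\deg\psi$.
\item If $|U|=2m-2$ and $z_0\notin U$, there is such a linear protocol with names in $U\cup\{z_0\}$. Moreover, $z_0$ occurs in no germ of order less than $m$, and the chain is $c^\circ+z_0\otimes\ell$, where $c^\circ$ and $\ell$ avoid $z_0$ and $\ell$ is a cycle.
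\end{enumerate}
\end{lemma}

\begin{proof}
In both cases, any chain on $U$ with a fixed name at one position and closed at the others is the core of a germ on $U$. Indeed, Lemma~\ref{fill} constructs the restrictions $\Phi_S|_T$ by induction on $|T|$, since at most $m-1$ positions are free and at least $2m-3$ names are available.

Start with $c_1=(\deg\psi)y$. Given $c_{k-1}$ and the germs of order less than $k$, use Lemma~\ref{fill} to choose $c_k$ with all its restrictions to $k-1$ positions equal to $c_{k-1}$. For $i\in[k]$, subtract from $c_k$ the chains $\widehat\Phi_i|_{[k]}$ of all germs constructed so far. By induction, the difference is closed at every $j\ne i$. Take its part with name $z$ at $i$ as the core of $\Phi^{k,i,z}$.

The only step that needs $2m-1$ names is the choice of $c_m$. In case (2), apply Lemma~\ref{fill} separately for each name in position $1$. This gives a chain $c^\circ$ on $U$ with $c^\circ|_{[m]\setminus j}=c_{m-1}$ for all $j\ne1$. Then $\ell=c_{m-1}-c^\circ|_{[m]\setminus1}$ is a cycle, and we take $c_m=c^\circ+z_0\otimes\ell$. A germ of order $m$ is just its core, so no further extension is needed.
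\end{proof}

From now on $N=2n-3$. Fix a name $x$. The next lemma moves solo germs to this name.

\begin{lemma}\label{move}
Let $y\ne x$. Let $\psi$ be the chain of a linear protocol for $n-1$ processes which uses at most $N-2$ names and avoids $y$. Then there is a linear protocol of degree zero for $n$ processes whose solo germ of name $y$ is $-\langle y,\psi\rangle$, and whose solo germs of names other than $x$ and $y$ vanish.
\end{lemma}

\begin{proof}
Suppose first that the given linear protocol avoids $x$, and consider $(x-y)\diamond\psi$. Its solo germs are $\langle x,\psi\rangle$, $-\langle y,\psi\rangle$, and the germs $\Psi\diamond(x-y)$ with $\Psi$ a solo germ of $\psi$. To remove the latter, place $x-y$ at $t$, and place $\Psi$ on the other positions with its distinguished position at $s$. This chain is closed at $t$. It defines germs $\Gamma$ of order two, one for $s<t$ and one for $s>t$, and the two $\widehat\Gamma$ add up to $\Psi\diamond(x-y)$. So exchanges remove these solo germs.

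In general, choose an unused name $x'\ne y$, and let $\psi'$ be obtained by replacing $x$ with $x'$. In each germ $\Psi$ of $\psi$ having name $x$, replace that name by $x-x'$. The resulting chains $\widetilde\Psi_S$ are closed at every element of $S$, and by \eqref{linear} they add up to $\psi-\psi'$. Placing $y$ at a further position $s$ gives germs $\Gamma_{S\cup s}=y\otimes\widetilde\Psi_S$ of order at least two, whose $\widehat\Gamma$ add up to $\langle y,\psi-\psi'\rangle$. Exchanges therefore reduce the claim for $\psi$ to the claim for $\psi'$.
\end{proof}

Call a linear protocol \emph{pointed} if its solo germs of names other than $x$ vanish. Assume now that $n$ satisfies the conditions of Theorem~\ref{main}. For each prime $p$ we will find a pointed linear protocol of degree prime to $p$. The conditions imply that either $s_p(n)\ge3$, or $p$ is odd and $n=2q$ with $q>1$ a power of $p$.

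\begin{proposition}\label{three}
If $s_p(n)\ge3$, there is a pointed linear protocol of degree prime to $p$.
\end{proposition}

\begin{proof}
Write $n$ as a sum of $s_p(n)$ powers of $p$. Since $n-2$ is not a prime power and $n\geq6$, these can be grouped into three positive parts $n_1,n_2,n_3$ with $n_2,n_3\ge2$. Adding the parts in base $p$ involves no carries, so by Kummer's theorem $n!/(n_1!\,n_2!\,n_3!)$ is prime to $p$.

Divide the names into sets $U_i$ of size $2n_i-1$, with $x\in U_1$. Lemma~\ref{block}(1) gives linear protocols $\alpha_i$ of degree one on $U_i$, with solo germs $\langle y_i,\psi_i\rangle$ and $y_1=x$. By induction on the number of processes, we may take $\psi_i$ to be the chain of a linear protocol on $2n_i-3$ names whenever $n_i\geq2$.

The shuffle $\alpha_1\diamond\alpha_2\diamond\alpha_3$ has degree prime to $p$. Its solo germ of name $y_2$ is $\langle y_2,\alpha_1\diamond\psi_2\diamond\alpha_3\rangle$, and the second entry uses at most $N-2$ names. Lemma~\ref{move} removes this germ, and likewise the one of name $y_3$.
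\end{proof}

When $n=2q$ only two blocks are available, and they have to share a name. To cancel the resulting collisions we use the sum of all transpositions, as in the Laplacian calculation of Friedman and Hanlon [FH].

\begin{lemma}\label{casimir}
Consider cycles on $l\ge4$ positions and $2l$ names. Let $Z_i$ be the span of those cycles which miss at least $i$ names. Let $\Omega=\sum_\tau\tau-l(l-2)$, where $\tau$ runs over the transpositions of names. If a cycle $\Theta$ is invariant under a transitive group $G$ of permutations of the positions, then $|G|\,\Omega\Theta\in Z_2$.
\end{lemma}

\begin{proof}
Let $\rho$ range over the transpositions of positions. Applied to a word, a transposition of names fixes it, swaps two of its letters, or replaces one letter by an unused name. On a cycle, the replacements at any one position add up to $-1$ times the cycle, because the cycle is closed there. Hence
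\[
\sum_\tau\tau\Theta=\Big(\binom l2-l\Big)\Theta+\sum_\rho\rho\Theta,
\qquad\text{so that}\qquad
\Omega\Theta=\sum_\rho(\rho-1)\Theta .
\]
By Lemma~\ref{octa}, it now suffices to show that $(1-\rho)\sum_{g\in G}g\,o\in Z_2$ for each $\rho$ and each octahedron $o=e_1\otimes\cdots\otimes e_l$.

Every $e_a$ is a difference of two names. Fix one name $y$ occurring in $e_a$, and expand the other factors in terms of differences with $y$. This shows that the antisymmetrized tensor $e_a\wedge e_b$ is a sum of cycles which each use three of its four names. It also shows that $e_a\wedge e_b\wedge e_c$ is a sum of cycles which each use four of its six names.

Let $\theta_{ab}$ be the class modulo $Z_2$ of the cycle having $e_a\wedge e_b$ in the two positions moved by $\rho$ and the other factors elsewhere. The first observation, applied to two disjoint pairs of positions, shows that the order of the other factors does not matter. The second shows that $\theta_{ab}+\theta_{bc}+\theta_{ca}=0$. Also $\theta_{ab}=-\theta_{ba}$, so $\theta_{ab}=\theta_a-\theta_b$ for suitable classes $\theta_a$. If $\rho$ swaps $i$ and $j$, the class in question is therefore $\sum_{g\in G}(\theta_{g(i)}-\theta_{g(j)})$. This vanishes since $G$ is transitive.
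\end{proof}

\begin{proposition}\label{twice}
If $n=2q$, where $q>1$ is a power of an odd prime $p$, there is a pointed linear protocol of degree prime to $p$.
\end{proposition}

\begin{proof}
Divide the $4q-3$ names into a single name $z_0$ and sets $U$ and $V$ of size $2q-2$. Shuffling linear protocols for $1$ and $q-2$ processes gives one with chain $\psi$ of degree $q-1$ on $2q-4$ names of $U$. Apply Lemma~\ref{block}(2), with $m=q$, to obtain a linear protocol $\alpha$ with solo germ $\langle y,\psi\rangle$ and chain $c^\circ+z_0\otimes\ell$.

If $\zeta$ is a cycle on $U$ missing a name $y'$, we may add the cycle $(z_0-y')\otimes\zeta$ to the chain and to the germs of order $q$. This changes $\ell$ by $\zeta$. By Lemma~\ref{octa} and the observation on $e_a\wedge e_b$ above, permuting the positions of $\ell$ changes it by a sum of such cycles. So after multiplying $\alpha$ by $q-1$, we may assume that $\ell$ is invariant under cyclic rotation of its $q-1$ positions.

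Let $\beta$ and $\ell'$ be copies of $\alpha$ and $\ell$ with $V$ in place of $U$. Form $\alpha\diamond\beta$, temporarily allowing words in which $z_0$ is repeated. All our definitions still make sense. The degree is $\binom{2q}{q}(q-1)^4$, which is prime to $p$.

The words with a repeated name are as follows. Each unordered splitting of $[n]$ into two $q$-sets contributes
\[
z_0\otimes z_0\otimes\Theta,\qquad\text{where }\Theta=\ell\otimes\ell'+\ell'\otimes\ell .
\]
Here $z_0$ occupies the least position of each part. In the sum \eqref{linear} for a position $s$, this term lies in the germs of order $q$ indexed by the part containing $s$. No other germs contain repeated names.

The cycle $\Theta$ has $l=2q-2$ positions and uses the $2l$ names in $U\cup V$. It is invariant under the transitive group $G$ generated by the rotations of the two parts and their interchange, which has order $2(q-1)^2$. Apply $|G|\,\Omega$ to the whole linear protocol, fixing the name $z_0$. This multiplies the degree by
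\[
|G|\Big(\binom{2l}{2}-l(l-2)\Big)=2(q-1)^2(2q-2)(2q-1),
\]
which is prime to $p$. By Lemma~\ref{casimir}, it replaces $\Theta$ by a sum of cycles $\zeta$, each missing two names $y_1,y_2\in U\cup V$.

For each splitting and each such $\zeta$, subtract
\[
(z_0-y_1)\otimes(z_0-y_2)\otimes\zeta
\]
from the chain. For every $s$, subtract it also from the germs just described, sorted by the name at $s$. This is a cycle, so the conditions of Definition~\ref{germ} and \eqref{linear} are preserved. All words with a repeated name have now cancelled.

Finally, the solo germs are integer combinations of copies of $\langle y,\psi\diamond\beta\rangle$ with the names permuted. Since $\psi\diamond\beta$ uses at most $(2q-4)+(2q-1)=N-2$ names, Lemma~\ref{move} makes the linear protocol pointed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Necessity was proved in Section~\ref{obstruct}. For sufficiency, note that the degrees of pointed linear protocols form a subgroup of $\mathbb Z$. By Propositions~\ref{three} and~\ref{twice}, no prime divides all its elements. So there is a pointed linear protocol of degree one, and Theorem~\ref{implies} applies.
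\end{proof}

\section{Exact values and the remaining gap}\label{last}

The link of the vertex $1$ in a protocol is a protocol for the other processes with one name fewer. Hence $R(n)\ge R(n-1)+1$; this is the reduction used in [ACHP]. Combining it with Proposition~\ref{rigid} gives the first statement below. The second then follows from Theorems~\ref{log} and~\ref{main}.

\begin{corollary}
We have $R(n)\ge n+q+1$ for every prime power $q\le n-3$. If $n$ satisfies the conditions of Theorem~\ref{main}, and either $n-4$ is a prime power or $s_2(n)=3$, then $R(n)=2n-3$.
\end{corollary}

Together with [CR1] and [CR2], this determines $R(n)$ for all $n\le57$. For $2\le n\le56$, the value is $2n-1$ when $n$ is a prime power and $2n-2$ otherwise, while $R(57)=111$. The first value we leave open is $R(58)$, which is $112$ or $113$.

In general we have $1\le 2n-R(n)\le\log_2(n+1)$, and $2n-R(n)\geq3$ for almost all $n$. Our construction stops at $2n-3$ names because Proposition~\ref{conical} needs the links of edges to be Cohen--Macaulay. With fewer names one would have to control the preimages of edges and larger faces as well as those of vertices.

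\begin{question}
Is $2n-R(n)$ unbounded?
\end{question}

\end{document}
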